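# Rectifiability without density: Alberti representations and the fibres of a chart

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bate and Li proved that a measure with $n$ independent Alberti representations and positive, finite $n$-densities is $n$-rectifiable. Bate and Weigt showed that positive upper density suffices. We assume nothing about density or dimension, and prove that the rectifiable part of the measure is exactly the atomic part of its disintegration along the chart. In general, the upper local dimension of the measure is $n$ plus that of the fibre measure. The results also hold for charts with values in any Carnot group.

## 1. Introduction

### 1.1 Previous results

Bate and Li [BL, Theorem 1.2] characterised $n$-rectifiable metric measure spaces as those that split into countably many pieces with $0<\Theta^n_*\le\Theta^{*n}<\infty$ almost everywhere and with one of three properties:

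- being an $n$-dimensional Lipschitz differentiability space;
- having $n$ independent Alberti representations;
- satisfying David's condition.

The best known improvement is due to Bate and Weigt [BW] (see also [B2]). For the first two properties it suffices that $\Theta^{*n}>0$ almost everywhere, or that the measure is carried by a set of $\sigma$-finite $\mathcal H^n$ measure. Antonelli, Le Donne and Merlo [ALM] extended the Bate–Li theorem to Carnot groups, keeping the assumption of positive lower density.

Without a size assumption, it is known that the chart pushes the measure forward to an absolutely continuous one [DR, DMR, DMMPR]. In particular the measure has dimension at least $n$ (see also [BKO]).

### 1.2 Setting

Throughout, $X$ is a complete separable metric space and $\mu$ is a finite Borel measure on it. Balls are open, and $N_rA$ is the open $r$-neighbourhood of $A$.

Let $\mathbb G$ be a Carnot group of homogeneous dimension $Q$, with its Carnot–Carathéodory distance. Let $V_1,\dots,V_m$ be orthonormal left-invariant horizontal fields, and let $\pi:\mathbb G\to\mathbb R^m$ be the horizontal projection. Haar measure, written $|\cdot|$ or $dy$, is normalised by $|B(y,r)|=r^Q$. It is a multiple of $\mathcal H^Q$.

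**The case of [BL] and [BW] is $\mathbb G=\mathbb R^n$, where $m=Q=n$, $V_i=\partial_i$ and $\pi=\mathrm{id}$.**

We call $\mu$ *$\mathbb G$-rectifiable* if $\mu\ll\mathcal H^Q$ and $\mu$ is carried by countably many biLipschitz images of compact subsets of $\mathbb G$. For $\mathbb R^n$ this is $n$-rectifiability [Ki].

A *fragment* is a 1-Lipschitz map $\gamma$ from a nonempty compact subset of $[0,1]$ to $X$. Fragments are metrised by the Hausdorff distance between their graphs. Given a Lipschitz map $\varphi:X\to\mathbb G$, put $\dot\gamma=(\pi\circ\varphi\circ\gamma)'$. A *cone* is a set $\{v\in\mathbb R^m:v\cdot e\ge\theta|v|\}$ with $|e|=1$ and $0<\theta<1$.

We say that $\mu$ has *$m$ $\varphi$-independent Alberti representations* if there are cones $\mathcal C_1,\dots,\mathcal C_m$ and finite measures $P_1,\dots,P_m$ on fragments such that any vectors $v_i\in\mathcal C_i\setminus\{0\}$ are linearly independent and
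$$\mu\ll\nu_i:=\int\gamma_\#\big(\mathcal L^1|_{\{t:\ \dot\gamma(t)\in\mathcal C_i\setminus\{0\}\}}\big)\,dP_i(\gamma),\qquad i=1,\dots,m.$$
The usual definitions imply this one, after cutting and reparametrising fragments.

We call $\varphi$ a *$\mu$-submersion* if this holds on each piece of a countable Borel partition of $\mu$-almost all of $X$. This property passes to every finite $\mu'\ll\mu$. Composing with a dilation, we always take submersions to be 1-Lipschitz.

A submersion satisfies $\varphi_\#\mu\ll dy$; we reprove this in §5. Hence
$$\mu=\int_{\mathbb G}\mu_y\,dy$$
for a Borel family of finite measures $\mu_y$ carried by the fibres $\varphi^{-1}(y)$. We write $\mu^x=\mu_{\varphi(x)}$.

### 1.3 New results

**Theorem 1.** *The following are equivalent.*

**(R)** *$\mu$ is $\mathbb G$-rectifiable.*

**(A)** *There are countably many Borel sets $U_i$ covering almost all of $X$, and Lipschitz maps $\varphi_i:U_i\to\mathbb G$, such that $\mu|_{U_i}$ has $m$ $\varphi_i$-independent Alberti representations and $\varphi_i^{-1}(y)$ is countable for almost every $y$.*

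**(A′)** *Condition (A) holds with the fibre condition replaced by $\Theta^{*Q}(\mu,\cdot)>0$ almost everywhere.*

*For $\mathbb G=\mathbb R^n$ they are also equivalent to:*

**(D)** *Almost all of $X$ is covered by countably many Borel sets $U_i$, each a Lipschitz differentiability space with a single chart $\varphi_i:U_i\to\mathbb R^n$ almost all of whose fibres are countable.*

The implications from (A) and (D) to (R) are new already for $\mathbb R^n$. The hypothesis of [BW] implies the fibre condition, by Eilenberg's inequality. The fibre condition by itself gives no bound on dimension: it holds for the graph of any continuous map from $[0,1]^n$ to a Banach space. The implication (A′)⇒(R) is [BW] for $\mathbb R^n$. It is new for non-abelian $\mathbb G$, where it removes the lower density assumption from the corresponding result of [ALM].

Theorem 1 follows from a description of the rectifiable part for an arbitrary submersion.

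**Theorem 2.** *Let $\varphi$ be a $\mu$-submersion and let $S=\{x:\mu^x(\{x\})>0\}$.*

(a) *Up to a $\mu$-null set, $S$ is a countable union of compact sets on which $\varphi$ is biLipschitz. The measure $\mu|_S$ is $\mathbb G$-rectifiable, and $0<\Theta_*^Q(\mu,\cdot)\le\Theta^{*Q}(\mu,\cdot)<\infty$ almost everywhere on $S$.*

(b) *$\mu(W\setminus S)=0$ for every Borel set $W$ of $\sigma$-finite $\mathcal H^Q$ measure, and $\Theta^{*Q}(\mu,\cdot)=0$ almost everywhere outside $S$.*

"Countable" in Theorem 1 cannot be weakened to "of Hausdorff dimension zero". To see this, apply (b) to the product of Lebesgue measure on $[0,1]^n$ and a non-atomic measure on a zero-dimensional Cantor set.

The next theorem also describes the unrectifiable part. Let $\underline d(\nu,x)$ and $\overline d(\nu,x)$ be the lower and upper limits of $\log\nu(B(x,r))/\log r$ as $r\to0$.

**Theorem 3.** *Let $\varphi$ be a $\mu$-submersion and let $s\ge0$. The following hold for $\mu$-almost every $x$.*

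(a) *For every $\delta>0$ and all sufficiently small $r$,*
$$\frac{\mu(B(x,r/8))}{|\log r|^2}\le r^Q\mu^x(B(x,r))\le\mu(B(x,80r))\left(|\log r|\,\frac{\mu(B(x,80r))}{\mu(B(x,r))}\right)^{\delta}.$$

(b) *If $\liminf_{r\to0}r^{-s}\mu^x(B(x,r))>0$, then $\liminf_{r\to0}r^{-Q-s}\mu(B(x,r))>0$.*

(c) *$\overline d(\mu,x)=Q+\overline d(\mu^x,x)$, with the value $\infty$ allowed. If this number is finite, then also $\underline d(\mu,x)=Q+\underline d(\mu^x,x)$.*

The main tool is a reverse Hölder inequality that requires no doubling condition.

**Theorem 4.** *Let $\varphi$ be a $\mu$-submersion, $1<p<\infty$ and $\varepsilon>0$. There are a compact set $K$ with $\mu(X\setminus K)<\varepsilon$ and constants $C,r_0>0$ such that*
$$\int\mu_y(A)^p\,dy\le C\,r^{-Q(p-1)}\mu(N_rA)^p$$
*whenever $0<r\le r_0$, $A\subset K$ is Borel, and $\varphi(A)$ lies in a ball of radius $r$.*

**Sources of ideas.** Lemma 7 is the positivity argument of De Philippis and Rindler [DR], in the quantitative form found in [BW]. That argument was first used in Carnot groups in [DMMPR]. Deducing rectifiability from atomic slices goes back to White [W] for flat chains and to Ambrosio and Kirchheim [AK] for normal currents. The iteration in §5 is in the style of Gehring's lemma, and the left inequality in Theorem 3(a) is a form of Marstrand's slicing argument. We neither use nor generalise David's condition.

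## 2. Approximate integration by parts

Fix a $\mu$-submersion $\varphi$. Embed $X$ isometrically in a separable Banach space $Y$, and give $Z=\mathbb G\times Y$ the maximum metric. We identify $X$ with its image under the isometric embedding $x\mapsto(\varphi(x),x)$, and we write $\varphi$ also for the projection $Z\to\mathbb G$.

Since $Z$ is geodesic, every fragment extends to a 1-Lipschitz curve $[0,1]\to Z$. The pairs (fragment, extension) form a closed set. So, given a finite measure on fragments, the extension can be chosen in a Borel way outside a null set [Ke, 18.1]. For a 1-Lipschitz curve $\gamma$ in $Z$ and a smooth $\zeta$ on $\mathbb G$, we have almost everywhere
$$|\dot\gamma|\le1,\qquad(\zeta\circ\varphi\circ\gamma)'=\sum_j\dot\gamma_j\,(V_j\zeta)\circ\varphi\circ\gamma.\tag{1}$$

For $\Lambda\ge1$, call $\mu$ *$\Lambda$-tame* if there are a $\sigma$-finite measure space $(\Omega,P)$, a measurable family of 1-Lipschitz curves $\gamma_\omega:[0,1]\to Z$, and real measurable functions $w_1,\dots,w_m$ on $\Omega\times[0,1]$ such that
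$$\mathrm{ev}_\#(w_k\dot\gamma\,dP\,dt)=e_k\,\mu,\qquad \mathrm{ev}_\#(|w_k|\,dP\,dt)\le\Lambda\mu.\tag{2}$$
Here $\mathrm{ev}(\omega,t)=\gamma_\omega(t)$, and $(e_k)$ is the standard basis of $\mathbb R^m$. Restrictions of a tame measure are tame.

**Lemma 5.** *There are Borel sets $E_\Lambda$, increasing to a set of full measure as $\Lambda\to\infty$, such that $\mu|_{E_\Lambda}$ is $\Lambda$-tame.*

*Proof.* By taking disjoint unions of the spaces $\Omega$, it suffices to treat one piece of the partition. Write $\mu=\rho_i\nu_i$, and let
$$T_i=\{(\gamma,t):t\in\operatorname{dom}\gamma,\ \dot\gamma(t)\in\mathcal C_i\setminus\{0\}\}.$$
Define $v_i$ by $\mathrm{ev}_\#(1_{T_i}\dot\gamma\,dP_i\,dt)=v_i\nu_i$. Then $v_i(x)$ is an average of vectors in $\mathcal C_i\setminus\{0\}$, so it lies in $\mathcal C_i\setminus\{0\}$. Hence there are Borel functions $c_{ki}$ with $e_k=\sum_ic_{ki}v_i$ $\mu$-almost everywhere.

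Put $E_\Lambda=\{\sum_{k,i}|c_{ki}|\le\Lambda\}$. Let $\Omega$ be the disjoint union of $m$ copies of the space of fragments, carrying $P_1,\dots,P_m$, and extend the fragments to curves. On the $i$th copy set
$$w_k(\gamma,t)=1_{T_i}(\gamma,t)\,(1_{E_\Lambda}\rho_ic_{ki})(\gamma(t)).$$
Then (2) holds for $\mu|_{E_\Lambda}$. ∎

We shall study the following distributional system for measures on $\mathbb G$:
$$V_iu=\sum_jV_ja_{ij}+b_i,\qquad i=1,\dots,m.\tag{3}$$
Pushing forward by the translation and dilation that take $B(y,r)$ to the unit ball preserves (3), with $b_i$ multiplied by $r$.

**Lemma 6.** *Let $\mu$ be $\Lambda$-tame and let $\varepsilon>0$. There are $r_0\in(0,1]$ and a measure $\alpha$ on $Z$ with $\alpha(Z)<\varepsilon$ such that the following holds. Let $0<\rho\le r_0$, let $f:Z\to[0,1]$ be $\rho^{-1}$-Lipschitz, and let $U=\{f>0\}$. Then $u=\varphi_\#(f\mu)$ satisfies (3) with*
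$$|a_{ij}|\le\varphi_\#(\alpha|_U),\qquad\rho|b_i|\le\varphi_\#\big((\Lambda\mu+\alpha)|_U\big).$$

*Proof.* Choose $\tilde w_i$, each a finite sum of functions $1_{\Omega'}(\omega)\theta(t)$ with $P(\Omega')<\infty$ and $\theta\in C_c^\infty(0,1)$, such that $\sum_i\|w_i-\tilde w_i\|_1<\varepsilon/2$. Then choose $r_0$ with $r_0\sum_i\|\partial_t\tilde w_i\|_1<\varepsilon/2$, and set
$$\alpha=\mathrm{ev}_\#\Big(\sum_i\big(|w_i-\tilde w_i|+r_0|\partial_t\tilde w_i|\big)\,dP\,dt\Big).$$

Let $\zeta\in C_c^\infty(\mathbb G)$. In the double integrals below, $f$ is evaluated at $\gamma_\omega(t)$, and $\zeta$ and $V_j\zeta$ at $\varphi(\gamma_\omega(t))$. By (1), (2) and integration by parts in $t$,
$$\int V_i\zeta\,du=\iint w_if\,\partial_t\zeta=\sum_j\iint(w_i-\tilde w_i)f\dot\gamma_j\,V_j\zeta-\iint\partial_t(\tilde w_if)\,\zeta .$$
So (3) holds, with $a_{ij}$ and $b_i$ the images under $\varphi\circ\mathrm{ev}$ of $(w_i-\tilde w_i)f\dot\gamma_j\,dP\,dt$ and $\partial_t(\tilde w_if)\,dP\,dt$. The bounds follow from $|\tilde w_i|\le|w_i|+|w_i-\tilde w_i|$ and from $|(f\circ\gamma_\omega)'|\le\rho^{-1}1_U\circ\gamma_\omega$ almost everywhere. ∎

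## 3. Two estimates on the group

Write $B_R$ for the ball of radius $R$ about the identity, and $(b*k)(x)=\int k(y^{-1}x)\,db(y)$. We use the following classical fact.

*There are functions $k_1,\dots,k_m$, smooth off the identity and homogeneous of degree $1-Q$, such that for all $\zeta\in C_c^\infty(\mathbb G)$ and $\lambda>0$,*
$$\zeta=\sum_i(V_i\zeta)*k_i,\qquad\big|\{|(V_j\zeta)*k_i|>\lambda\}\big|\le C\|\zeta\|_1/\lambda.\tag{4}$$

In $\mathbb R^n$ take $k_i=c\,x_i/|x|^n$. In the other cases $Q\ge3$, and we take $k_i=V_i^R\Gamma$. Here $\Gamma$ is Folland's fundamental solution of $\sum V_i^2$ [Fo, §2], and $V_i^R$ is the right-invariant field corresponding to $V_i$. In both cases $(V_j\zeta)*k_i=\zeta*V_j^Rk_i$ is convolution with a distribution that is homogeneous of degree $-Q$ and smooth off the identity. Such an operator is bounded on $L^2$ [Fo, §1], and hence is of weak type $(1,1)$ by Calderón–Zygmund theory [CW].

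Set $q=(Q+1)/Q$ and $\kappa=1/(Q+2)$. Note that $k_i\in L^q_{\rm loc}$.

**Lemma 7.** *Let $u\ge0$, $a_{ij}$ and $b_i$ be finite measures, compactly supported in $B_2$, that satisfy (3). Suppose that $\sum\|a_{ij}\|\le\tau\le1$ and $\sum\|b_i\|\le1$. Then $g=\sum_ib_i*k_i$ satisfies*
$$|u-g\,dy|(B_2)\le C\tau^\kappa,\qquad C=C(\mathbb G).$$

*Proof.* Mollification on the left commutes with the $V_i$ and with right convolution. By lower semicontinuity of total variation, we may therefore assume that $u$, $a_{ij}$ and $b_i$ are smooth.

By (4), the function $h=u-g$ equals $\sum_{i,j}(V_ja_{ij})*k_i$, and $|\{|h|>\lambda\}|\le C\tau/\lambda$. We have $\|g\|_{L^q(B_3)}\le C$, and $h^-\le|g|$ because $u\ge0$. Hölder's inequality, with $\lambda=\tau^\kappa$, gives
$$\int_{B_3}h^-\le\lambda|B_3|+C(\tau/\lambda)^{1/(Q+1)}\le C\tau^\kappa .$$

Fix $\chi\in C_c^\infty(B_3)$ with $1_{B_2}\le\chi\le1$. The functions $\chi_i(y)=\int\chi(yz)k_i(z)\,dz$ are smooth, so
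$$\Big|\int\chi h\Big|=\Big|\sum_{i,j}\int a_{ij}V_j\chi_i\Big|\le C\tau .$$
Now use $\int\chi|h|=\int\chi h+2\int\chi h^-$. ∎

**Lemma 8.** *For every $\sigma>0$ there is $\delta>0$ with the following property. Suppose that a measurable function $u:\mathbb G\to[0,1]$ satisfies (3), and that*
$$\Big(\sum|a_{ij}|+r\sum|b_i|\Big)(B(y,2r))\le\delta r^Q .$$
*Then one of the sets $\{u=0\}$ and $\{u=1\}$ meets $B(y,r)$ in measure less than $\sigma r^Q$.*

*Proof.* We may assume $B(y,r)=B_1$. Suppose that $u^\ell,a^\ell,b^\ell$ are counterexamples with $\delta\to0$. Fix a nonnegative $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Then $\chi u^\ell$ satisfies (3) with data $\chi a^\ell_{ij}$ and
$$\tilde b_i^\ell=\chi b_i^\ell+(V_i\chi)u^\ell-\sum_j(V_j\chi)a_{ij}^\ell .$$
The masses of $\chi a_{ij}^\ell$ tend to $0$, and those of $\tilde b_i^\ell$ are bounded. By Lemma 7, $\chi u^\ell-\sum_i\tilde b_i^\ell*k_i\to0$ in $L^1(B_2)$.

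The sequence $\tilde b_i^\ell*k_i$ is precompact in $L^1(B_2)$: approximate $k_i$ in $L^1(B_4)$ by smooth kernels and apply Arzelà–Ascoli. So a subsequence of $u^\ell$ converges in $L^1(B_1)$. The limit is annihilated by the $V_i$, hence by their brackets, and so it is constant on $B_1$. This is impossible, because each $u^\ell$ takes each of the values $0$ and $1$ on a subset of $B_1$ of measure at least $\sigma$. ∎

## 4. Covering without doubling

**Lemma 9.** *Let $\mu$ and $\alpha$ be finite Borel measures on a separable metric space $Z$.*

(a) *For each $\tau>0$ there is a closed set $K$ with $\mu(Z\setminus K)\le\alpha(Z)/\tau$ such that*
$$\alpha(N_{r/4}A)\le\tau\mu(N_rA)\qquad\text{for all }A\subset K,\ 0<r\le1 .$$

(b) *Let $E$ be Borel. For $\mu$-almost every $x\in E$ there is $C_x$ such that $\mu(B(x,r))\le C_x\,\mu(E\cap B(x,5r))$ for all $0<r\le1$.*

(c) *Let $E\subset\operatorname{spt}\mu$ be Borel and let $r>0$. There are countably many disjoint balls $B(x_j,r)$ and a Borel partition $E=\bigcup E_j$ such that $E_j\subset B(x_j,2r)$ and $\mu(B(x,r))\le2\mu(B(x_j,r))$ for $x\in E_j$.*

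*Proof.* (a) Let $r_k=2^{-k}$. We define disjoint sets $S_0,S_1,\dots$ inductively. At step $k$, take a maximal disjoint family of Borel sets $T\subset Z\setminus\bigcup_{j<k}S_j$ with $\alpha(T)>\tau\mu(N_{r_k}T)$. This family is countable, and its union $S_k$ satisfies $\tau\mu(N_{r_k}S_k)\le\alpha(S_k)$. Hence $K=Z\setminus\bigcup_kN_{r_k}S_k$ has the required measure.

If $A\subset K$, then $N_{r_k}A$ misses $S_0,\dots,S_k$. Maximality gives $\alpha(N_{r_k}A)\le\tau\mu(N_{2r_k}A)$. Now choose $r_k\in[r/4,r/2)$.

(b) Consider the points $x\in E$ with $\mu(E\cap B(x,5r))<\delta\mu(B(x,r))$ for some $r\le1$. By the $5r$-covering lemma they form a set of measure at most $\delta\mu(Z)$. Let $\delta\to0$.

(c) Say that $x\in E$ has class $l$ if $2^{-l-1}<\mu(B(x,r))/\mu(Z)\le2^{-l}$. For $l=0,1,\dots$ in turn, select a maximal set of points of class $l$ subject to all selected points being $2r$-separated. Every point of class $l$ is at distance less than $2r$ from a selected point of class at most $l$. Assign it to the first such point. ∎

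## 5. The reverse Hölder inequality

**Proposition 10.** *Let $\mu$ be $\Lambda$-tame. There is $C_0=C_0(\mathbb G,\Lambda)$ with the following property. For all $\eta,\varepsilon>0$ there are $r_0\in(0,1]$ and a closed set $K$ with $\mu(Z\setminus K)<\varepsilon$ such that, if $A\subset K$, $r\le r_0$, $\varphi(A)\subset B(y,r)$ and $M=\mu(N_rA)$, then*
$$\varphi_\#(\mu|_{N_{r/8}A})\le C_0Mr^{-Q}\,dy+\beta\tag{5}$$
*for a positive measure $\beta$ of mass at most $\eta M$.*

It is essential that $C_0$ does not depend on $\eta$.

*Proof.* Let $\tau\in(0,1)$ be small. Apply Lemma 6 with $\alpha(Z)<\tau\varepsilon$, and let $K$ be given by Lemma 9(a). Then $\alpha(N_{r/4}A)\le\tau M$. We may assume $M>0$.

Put $\rho=r/(8(Q+1))$. For $0\le l\le Q+1$ let
$$U_l=N_{r/8+l\rho}A\subset N_{r/4}A,\qquad\nu_l=\varphi_\#(\mu|_{U_l}).$$
For $l\le Q$, take a $\rho^{-1}$-Lipschitz function $f_l$ of $\operatorname{dist}(\cdot,A)$ with $1_{U_l}\le f_l\le1_{U_{l+1}}$.

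Move $B(y,r)$ to $B_1$ and divide all measures by $M$. Below, constants depend only on $\mathbb G$ and $\Lambda$. By Lemma 6, the measure $\varphi_\#(f_l\mu)\ge\nu_l$ satisfies (3) with data compactly supported in $B_2$, and
$$\|a_{ij}\|\le\tau,\qquad|b_i|\le C(\nu_{l+1}+\alpha'),\qquad\|\nu_{l+1}\|\le1,\qquad\|\alpha'\|\le\tau .$$

Let $J=1_{B_4}\max_i|k_i|\in L^1\cap L^q$. Lemma 7, applied after division by a constant, gives
$$\nu_l\le C\,\nu_{l+1}*J+\beta_l,\qquad\beta_l\ge0,\quad\|\beta_l\|\le C\tau^\kappa .$$
Here the term $C\alpha'*J$ has been included in $\beta_l$. Iterating over $l=0,\dots,Q$ gives
$$\nu_0\le C\,\nu_{Q+1}*J^{*(Q+1)}+\beta,\qquad\|\beta\|\le C\tau^\kappa .$$
By Young's inequality, $J^{*l}\in L^{q_l}$ with $1/q_l=1-l/(Q+1)$. So $J^{*(Q+1)}$ is bounded, and the first term is at most a constant $C_0$. Finally choose $\tau$ with $C\tau^\kappa\le\eta$. ∎

**Proof of Theorem 4 and of $\varphi_\#\mu\ll dy$.** The right side of the inequality is monotone in $\mu$. By Lemma 5 and inner regularity, we may therefore assume that $\mu$ is tame and look for a closed set $K$. Set $C_1=5^Q(C_0+1)$ and choose
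$$\eta\le40^{-Q}\quad\text{with}\quad5^QC_1^p\eta\le\tfrac12 .$$
Take $K$ and $r_0$ from Proposition 10.

Call $(A,y,r)$ *admissible* if $A\subset K$ is Borel, $r\le r_0$ and $\varphi(A)\subset B(y,r)$. To such a triple attach the numbers $M=\mu(N_rA)$ and $D=Mr^{-Q}$.

*Claim.* Given an admissible triple, there are disjoint Borel sets $O_i\subset\mathbb G$ and admissible triples $(A_i,z_i,r_i)$, with $A_i=A\cap\varphi^{-1}(O_i)$, such that
$$D_i\le C_1D,\qquad\sum_iM_i\le5^QC_1\eta M,\qquad\varphi_\#(\mu|_{A\setminus\bigcup A_i})\le C_1D\,dy .\tag{6}$$

The claim is trivial if $M=0$. Otherwise take $\beta$ from (5), and let $O$ be the open set of points $z$ such that $\beta(B(z,s))>Ds^Q$ for some $s>0$. Every such $s$ is less than $\eta^{1/Q}r\le r/40$.

For each $z\in O$ choose such an $s$ exceeding half the supremum of all of them. The $5r$-covering lemma gives disjoint balls $B(z_i,s_i)$ such that the balls $B(z_i,r_i)$, with $r_i=5s_i<r/8$, cover $O$. By the choice of radii,
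$$\beta(B(z_i,2r_i))\le D(2r_i)^Q,\qquad\sum_iDr_i^Q\le5^Q\eta M .$$
Partition $O$ into Borel sets $O_i\subset B(z_i,r_i)$. Since
$$N_{r_i}A_i\subset N_{r/8}A\cap\varphi^{-1}(B(z_i,2r_i)),$$
inequality (5) gives $M_i\le(C_0+1)D(2r_i)^Q\le C_1Dr_i^Q$. This proves the first two parts of (6).

For $z\notin O$ we have $\beta(B(z,s))\le D|B(z,s)|$ for all $s$. The $5r$-covering lemma and outer regularity then give $\beta|_{\mathbb G\setminus O}\le5^QD\,dy$. Together with (5), this proves the third part.

Now apply the claim to each new triple, and repeat, with $(A,y,r)$ as generation $0$. In generation $k$ the numbers $D_i$ are at most $C_1^kD$, and the numbers $M_i$ sum to at most $(5^QC_1\eta)^kM$, which tends to $0$.

Let $A^{(k)}$ be the set of points that lie in a set of generation $k$ but in none of generation $k+1$. These sets cover almost all of $A$ and lie over disjoint Borel subsets of $\mathbb G$. By (6), $\varphi_\#(\mu|_{A^{(k)}})$ has a density bounded by $C_1^{k+1}D$, and its mass is at most $(5^QC_1\eta)^kM$. Hence $\varphi_\#(\mu|_A)$ has a density $h$, and
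$$\int h^p\le\sum_{k\ge0}(C_1^{k+1}D)^{p-1}(5^QC_1\eta)^kM\le2C_1^{p-1}D^{p-1}M .$$

Covering $\mathbb G$ by balls of radius $r_0$ and letting $\varepsilon\to0$ shows that $\varphi_\#\mu\ll dy$. Then $h(y)=\mu_y(A)$ almost everywhere, and the last display is Theorem 4. ∎

## 6. Rectifiability

**Proof of Theorem 2(a).** The set $S$ is Borel and meets each fibre in a countable set. By the Lusin–Novikov theorem [Ke, 18.10] and inner regularity, it suffices to treat a compact set $K\subset S$ on which $\varphi$ is injective.

Let $E=\varphi(K)$, and let $\psi:E\to K$ be the inverse map, which is continuous. Since
$$\mu|_K=\int_E\mu_y(\{\psi(y)\})\,\delta_{\psi(y)}\,dy$$
with positive weights, $\mu|_K$ is equivalent to $\psi_\#(dy|_E)$. We may therefore replace $\mu$ by $\psi_\#(dy|_E)$. After a further decomposition by Lemma 5, we may also assume that this measure is $\Lambda$-tame. We must show that $\psi$ is Lipschitz on countably many compact sets covering almost all of $E$.

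*Step 1: a good set.* Let $\sigma=2^{-Q}/10$, and take $\delta\le1$ from Lemma 8. Let
$$L=2^{Q+1}m(\Lambda+1)/\delta,\qquad0<\varepsilon\le\delta/(2^{Q+1}m^2).$$
Apply Lemma 6 with $\alpha(Z)<\varepsilon^2$. By the maximal inequality and the Lebesgue density theorem in $\mathbb G$, there are a compact set $E'\subset E$ with $|E\setminus E'|\le(5^Q+1)\varepsilon$ and a radius $r_1\le r_0/L$ such that
$$\varphi_\#\alpha(B(y,2r))\le\varepsilon(2r)^Q,\qquad|B(y,r)\setminus E|\le\sigma r^Q\qquad(y\in E',\ 0<r\le r_1).$$

*Step 2: concentration.* Let $F:Z\to\mathbb R$ be any 1-Lipschitz function, and let $y\in E'$ and $r\le r_1$. For $t\in\mathbb R$, apply Lemma 6 with $\rho=Lr$ to
$$f=\min\{1,(F-t)^+/(Lr)\}.$$
The function $u=1_E\,f\circ\psi$ satisfies (3) with
$$\Big(\sum|a_{ij}|+r\sum|b_i|\Big)(B(y,2r))\le\Big(m^2\varepsilon+\frac{m(\Lambda+1)}L\Big)(2r)^Q\le\delta r^Q .$$
By Lemma 8, one of the sets $\{F\circ\psi\le t\}$ and $\{F\circ\psi\ge t+Lr\}$ meets $B(y,r)$ in measure less than $\sigma r^Q$.

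Let $t(y,r)$ be a median of $F\circ\psi$ on $E\cap B(y,r)$. Use the last conclusion with $t=t(y,r)$ and with $t=t(y,r)-Lr$. Since $(1-\sigma)/2\ge\sigma$, we obtain
$$\big|B(y,r)\setminus\{z\in E:|F(\psi(z))-t(y,r)|<Lr\}\big|\le3\sigma r^Q .\tag{7}$$

*Step 3: chaining.* Suppose that $y,y'\in E'$, $r\le r_1$ and $B(y',r/2)\subset B(y,r)$. We have $3\sigma r^Q+3\sigma(r/2)^Q<(r/2)^Q$. So some point of $B(y',r/2)$ avoids both exceptional sets in (7), and therefore
$$|t(y,r)-t(y',r/2)|\le2Lr .$$
Take $y'=y$ and sum over the radii $2^{-k}r$. By continuity of $\psi$, this gives $|t(y,r)-F(\psi(y))|\le4Lr$.

For distinct $y,y'\in E'$ with $r:=2d(y,y')\le r_1$, it follows that
$$|F(\psi(y))-F(\psi(y'))|\le4Lr+2Lr+2Lr=16L\,d(y,y').$$
Neither $E'$ nor $r_1$ depends on $F$, so we may take $F=d(\cdot,\psi(y))$. Thus $\psi$ is $16L$-Lipschitz on every subset of $E'$ of diameter at most $r_1/2$. Letting $\varepsilon\to0$ gives the biLipschitz decomposition.

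*Step 4: densities.* Return to the original $\mu$. Since $\varphi$ is 1-Lipschitz and $\varphi_\#\mu\ll dy$, we have $\mu\ll\mathcal H^Q$. Hence $\mu|_S$ is $\mathbb G$-rectifiable. If $x$ lies in a piece $K$ on which $\varphi$ has an $L'$-Lipschitz inverse, then
$$\varphi_\#(\mu|_K)(B(\varphi(x),r/L'))\le\mu(B(x,r))\le\varphi_\#\mu(B(\varphi(x),r)).$$
Lebesgue differentiation in $\mathbb G$ gives the density bounds. ∎

**Proof of Theorem 2(b).** Eilenberg's inequality [Fe, 2.10.11] states that
$$\int\#(W\cap\varphi^{-1}(y))\,d\mathcal H^Q(y)\le\mathcal H^Q(W).$$
So a set $W$ of $\sigma$-finite measure meets almost every fibre in a countable set. As $\mu_y$ has no atoms outside $S$, we get $\mu(W\setminus S)=0$. By the $5r$-covering lemma, the set $\{\Theta^{*Q}(\mu,\cdot)>0\}$ has $\sigma$-finite $\mathcal H^Q$ measure. This gives the last assertion. ∎

**Proof of Theorem 1.** Assume (A) or (A′). Extend $\varphi_i$ to $\overline{U_i}$ and apply Theorem 2 to $\mu|_{U_i}$. Under (A), almost every fibre measure is carried by a countable set. Under (A′), $\mu$ is carried by a set of $\sigma$-finite $\mathcal H^Q$ measure. In both cases $S$ has full measure, and (R) follows.

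Conversely, assume (R). Let $\psi:E\to U$ be one of the biLipschitz parametrisations, and let $\varphi=\psi^{-1}$, which is injective. Then $\mu|_U\ll\psi_\#(dy|_E)$. For a small $c>0$, consider the fragments $t\mapsto\psi(y\exp(ctV_j))$, with $y$ distributed by Haar measure on the compact set where the domain is nonempty. They satisfy $\dot\gamma=ce_j$. By right invariance of Haar measure, they represent $\psi_\#(dy|_E)$. This gives (A), and Theorem 2(a) then gives (A′).

If $\mathbb G=\mathbb R^n$, Rademacher's theorem makes $U$ a Lipschitz differentiability space with chart $\varphi$, as noted in [BL]. This gives (D). Finally, (D) implies (A) by [B1, Theorem 6.6]: an $n$-dimensional chart $(U,\varphi)$ splits into countably many pieces, each with $n$ $\varphi$-independent Alberti representations. ∎

## 7. Proof of Theorem 3

Applying Lemma 9(b) to each $\mu_y$ shows the following. For any Borel set $E$ and almost every $x\in E$,
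$$\mu^x(B(x,r))\le C_x\,\mu^x(E\cap B(x,5r))\qquad(0<r\le1).\tag{8}$$

**Part (a), left inequality.** For $r=2^{-k}$ with $k\ge1$, let $E$ be the set of $x\in\operatorname{spt}\mu$ with
$$r^Q\mu^x(B(x,4r))<|\log r|^{-3/2}\mu(B(x,r)).$$
Take $x_j$ and $E_j$ from Lemma 9(c). For each $x\in E_j$ we have $E_j\subset B(x,4r)$. Hence, for every $y$,
$$\mu_y(E_j)\le2r^{-Q}|\log r|^{-3/2}\mu(B(x_j,r)).$$
Also $\varphi(E_j)$ lies in a ball of radius $2r$. Integrating in $y$ and summing in $j$ gives $\mu(E)\le2^{Q+1}|\log r|^{-3/2}\mu(X)$.

These bounds are summable in $k$, so almost every $x$ lies in only finitely many of the sets $E$. For a general small $r$, use a dyadic radius in $(r/8,r/4]$.

**Part (a), right inequality.** Fix $\delta>0$, and take $K\subset\operatorname{spt}\mu$ from Theorem 4 with $p=1+2/\delta$. For small $r=2^{-k}$, let $E$ be the set of $x\in K$ with
$$r^Q\mu^x(K\cap B(x,r))>\mu(B(x,8r))\left(|\log r|\frac{\mu(B(x,8r))}{\mu(B(x,r))}\right)^\delta .$$
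Take $x_j$ and $E_j$ from Lemma 9(c), and put
$$A_j=K\cap B(x_j,3r),\quad M_j=\mu(B(x_j,6r)),\quad\lambda_j=M_j\left(\frac{|\log r|\,M_j}{2\mu(B(x_j,r))}\right)^\delta .$$
For $x\in E_j$ we have $K\cap B(x,r)\subset A_j$ and $B(x_j,6r)\subset B(x,8r)$. Therefore $r^Q\mu^x(A_j)>\lambda_j$. Theorem 4 at radius $3r$ now gives
$$\mu(E_j)\le\int\mu_y(A_j)\Big(\frac{r^Q\mu_y(A_j)}{\lambda_j}\Big)^{p-1}dy\le CM_j\Big(\frac{M_j}{\lambda_j}\Big)^{p-1}\le\frac{4C\mu(B(x_j,r))}{|\log r|^2}.$$
So $\mu(E)\le4C\mu(X)|\log r|^{-2}$, and Borel–Cantelli applies again.

For a general small $r$, use (8) for the set $K$ and a dyadic radius in $[5r,10r)$. This proves the required inequality almost everywhere on $K$, up to the factor $C_x$. The expression raised to the power $\delta$ tends to infinity, so $C_x$ is absorbed on replacing $\delta$ by $2\delta$. Finally let $\mu(X\setminus K)\to0$, and let $\delta\to0$ along a sequence.

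**Part (b).** Restrict $\mu$ to the set where the hypothesis holds, and then to a tame piece. By (8) the hypothesis survives almost everywhere. The conclusion for the restriction implies the conclusion for $\mu$. So we may assume that $\mu$ is tame and that the hypothesis holds almost everywhere.

Put $\theta=16^{-(Q+s+1)}$ and $\eta=\theta/3$, and fix $\varepsilon>0$. For small $c>0$, the set
$$F=\{x:\mu^x(B(x,r))\ge cr^s\text{ for all }0<r\le1\}$$
satisfies $\mu(Z\setminus F)<\eta\varepsilon$. Let $K$ be the intersection of the set from Proposition 10 with the set from Lemma 9(a) for $\alpha=\mu|_{Z\setminus F}$ and $\tau=\eta$. Then $\mu(Z\setminus K)<2\varepsilon$.

Let $c'=16^{-s}c/(2C_0)$. We claim that if $A\subset K$, $r\le r_0$ and $\varphi(A)\subset B(y,r)$, then
$$M:=\mu(N_rA)\le c'r^{Q+s}\quad\Longrightarrow\quad\mu(N_{r/16}A)\le\theta M .\tag{9}$$

Let $H(z)=\mu_z(N_{r/8}A)$. For $x\in F\cap N_{r/16}A$ we have $B(x,r/16)\subset N_{r/8}A$, and so
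$$H(\varphi(x))\ge c(r/16)^s\ge2C_0Mr^{-Q}.$$
By (5),
$$\mu(F\cap N_{r/16}A)\le\int_{\{H\ge2C_0Mr^{-Q}\}}H\le2\int(H-C_0Mr^{-Q})^+\le2\eta M .$$
By Lemma 9(a), $\mu(N_{r/16}A\setminus F)\le\eta M$. Adding the two bounds proves (9).

Fix a countable base of open sets. By Lebesgue differentiation, almost every $x\in K$ satisfies, for every basic set $U\ni x$,
$$\lim_{\rho\to0}\rho^{-Q}\mu\big(K\cap U\cap\varphi^{-1}B(\varphi(x),\rho)\big)=\mu^x(K\cap U)>0 .\tag{10}$$

Suppose that such a point $x$ has $\mu(B(x,2r))\le c'r^{Q+s}$ for some $r\le r_0$. Choose a basic set $U$ with $x\in U\subset B(x,r)$, and put
$$r_k=16^{-k}r,\qquad A_k=K\cap U\cap\varphi^{-1}B(\varphi(x),r_k).$$
We have $N_rA_0\subset B(x,2r)$, $A_{k+1}\subset A_k$ and $\theta^kr^{Q+s}\le r_k^{Q+s}$. Induction using (9) therefore gives
$$\mu(A_k)\le\mu(N_{r_k}A_k)\le\theta^kc'r^{Q+s}=o(r_k^Q).$$
This contradicts (10). Hence $\mu(B(x,2r))>c'r^{Q+s}$ for all $r\le r_0$. Let $\varepsilon\to0$.

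**Part (c).** Take logarithms in the left inequality of (a). This gives $d(\mu,x)\ge Q+d(\mu^x,x)$, both for $d=\underline d$ and for $d=\overline d$.

Suppose that $\overline d(\mu,x)<t<\infty$. Then the expression raised to the power $\delta$ in (a) is at most $r^{-t}$ for small $r$. The right inequality gives $d(\mu,x)\le Q+d(\mu^x,x)+\delta t$ for both dimensions. Letting $\delta\to0$ proves both formulas.

Finally, apply (b) for all integers $s\ge 0$. It shows that, almost everywhere, $\overline d(\mu^x,x)<\infty$ implies $\overline d(\mu,x)<\infty$. So the first formula also holds when $\overline d(\mu,x)=\infty$. ∎

## 8. Two consequences

Bate and Li deduced that an Ahlfors $n$-regular, $n$-dimensional Lipschitz differentiability space is rectifiable. We can now treat the case where the two dimensions differ.

**Corollary 11.** *Let $(U,\varphi)$ be an $n$-dimensional chart in an Ahlfors $s$-regular Lipschitz differentiability space. For almost every $x\in U$, the fibre $U\cap\varphi^{-1}(\varphi(x))$ has Hausdorff dimension exactly $s-n$.*

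*Proof.* By [B1, Theorem 6.6], $\varphi$ is a $\mu|_U$-submersion. The measure $\mu|_U$ has local dimension $s$ almost everywhere. By Theorem 3(c), almost every nonzero fibre measure has local dimension $s-n$ almost everywhere. The mass distribution principle gives the lower bound. Eilenberg's inequality $\int^*\mathcal H^{s-n}(U\cap\varphi^{-1}(y))\,dy\le C\mathcal H^s(U)$ [Fe, 2.10.25] gives the upper bound. ∎

For Lipschitz maps from the $n$th Heisenberg group to $\mathbb R^{2n}$, Antonelli and Young [AY] prove a finer statement, an exact coarea formula.

The second consequence strengthens the result of [BW] that a metric $n$-current whose support has finite $\mathcal H^n$ measure is rectifiable.

**Corollary 12.** *An Ambrosio–Kirchheim $n$-current $T$ of finite mass in $X$, not necessarily normal, is rectifiable if and only if the following holds. For every Lipschitz $\varphi:X\to\mathbb R^n$, the mass $\|T\|$ is carried by a Borel set that meets Lebesgue-almost every fibre of $\varphi$ in a countable set.*

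*Proof.* Rectifiability of $T$ means that $\|T\|$ is $n$-rectifiable. Necessity follows from Eilenberg's inequality. For sufficiency, Schioppa [S, Theorem 1.3] shows that $\|T\|$ splits into countably many pieces, each with $n$ independent Alberti representations for some Lipschitz map $X\to\mathbb R^n$. The hypothesis makes the fibre measures on each piece atomic, and Theorem 2(a) applies. ∎
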